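\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}
\renewcommand{\baselinestretch}{1.1}

\newcommand{\IP}{\mathbb{P}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IB}{\mathbb{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\wt}{\widetilde}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\begin{document}

\title[Braid Orbits of Stokes Matrices]{Braid Orbits of Stokes Matrices and the Transcendence of Frobenius Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
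\maketitle

\section{Introduction}

This paper determines, in every rank, the Zariski closures of the infinite braid group orbits on Stokes matrices, and derives consequences for Frobenius manifolds and for arithmetic.

Let $U_+$ be the space of $n\times n$ upper triangular matrices with ones on the diagonal. These are the Stokes matrices of semisimple Frobenius manifolds, and the braid group action on $U_+$ describes their analytic continuation \cite{Du1}. The action preserves the Dubrovin--Ugaglia Poisson structure \cite{Ug}, which Boalch \cite{Bo} obtained from the Poisson Lie group dual to $GL_n(\IC)$. We will see that its symplectic leaves are essentially the only constraint on an infinite orbit.

It is convenient to lift the action. A \emph{Stokes basis} of a vector space $K$ with a bilinear form $\chi$ is a basis $e=(e_1,\dots,e_n)$ whose Gram matrix $S=(\chi(e_i,e_j))$ lies in $U_+$. Up to signs it is determined by the flag that it spans. Orbits will always be taken under braids together with sign changes. We call $S$ (or $e$) \emph{indecomposable} if no simultaneous permutation of rows and columns makes $S$ block diagonal. The basic result is:

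\begin{thm}\label{thm:dense}
Let $e$ be an indecomposable Stokes basis of a complex vector space $K$, with Gram matrix $S$. Either the orbit of $S$ is finite, or the orbit of $e$ is Zariski dense in the flag variety of $K$. In the second case the orbit of $S$ is Zariski dense in the set of all matrices of $U_+$ congruent to $S$.
\end{thm}

By Bondal \cite{Bon}, the components of this last set are symplectic leaves. The finite orbits come from finite Coxeter groups, by Dubrovin--Mazzocco \cite{DM} for $n=3$ and Stefanov \cite{St} in general. Density in the leaf was known for $n=3$, from the work of Cantat and Loray \cite{CL}. For $n=4$ the leaves are related to $SL_2$ character varieties \cite{FW}, where orbit closures have been studied by Golsefidy and Tamam \cite{GT}. As in those studies of orbit closures, we use Goldman's idea \cite{Go} of replacing a twist of infinite order by the flow that it generates.

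There are two applications. The first concerns a remark of Dubrovin, recalled in the introduction of \cite{Bo}: the potential of the quantum cohomology of $\IP^2$ is not algebraic, because the Markoff equation has infinitely many solutions. One would like to know how far from algebraic such potentials are. A Frobenius manifold has a \emph{calibration} $\Phi=1+\Phi_1z+\Phi_2z^2+\cdots$, a series of matrix-valued functions in which $\Phi_1$ is the Hessian of the potential. In quantum cohomology the entries of the $\Phi_k$ are the genus zero two-point descendant correlators.

\begin{thm}\label{thm:trans}
Let $M$ be a semisimple Frobenius manifold of dimension $n$ whose Stokes matrix is indecomposable and has an infinite orbit. Then the entries of the $\Phi_k$ generate a field of transcendence degree exactly $n(n+1)/2$ over $\IC$.

If no two eigenvalues of the grading operator differ by an integer greater than $1$, then the $n(n+1)/2$ second derivatives of the potential are algebraically independent.
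\end{thm}

More precisely, the only algebraic relations among the $\Phi_k$ are those imposed at a semisimple point by unitarity and homogeneity. No genericity is assumed, so the theorem covers the particular solutions of WDVV that occur in geometry. It applies to every Fano manifold of dimension at least two with convergent semisimple quantum cohomology (Corollary \ref{cor:fano}). For $n=3$ the underlying equation is a case of Painlev\'e VI, whose transcendence was established by Watanabe \cite{Wa}; see also \cite{CL}.

The second application is a strong approximation theorem. For $n=3$ the leaves lie in the Markoff surfaces $x^2+y^2+z^2-xyz=\text{const}$. McCullough and Wanderley \cite{MW} conjectured that, apart from explicit exceptions, the points of such a surface modulo $p$ form a single orbit. W.~Chen \cite{Ch2} has recently proved this for all large $p$, building on \cite{BGS,Ch1,KN}. Taking that theorem as an input we treat all ranks.

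\begin{thm}\label{thm:modp}
For each $n\ge3$ there are a number $p_0$ and a finite set $\cS_n$ of Stokes matrices, with algebraic integer entries and finite orbits, having the following property. Let $p>p_0$ be prime and let $\chi$ be a bilinear form on $\IF_p^n$ whose symmetric part has rank at least $3$. Then all indecomposable Stokes bases whose Gram matrices are not reductions of members of $\cS_n$ lie in one orbit.
\end{thm}

For example, if $m\ge2$ and $p$ is large, then every Stokes basis of $K_0(\IP^m)\otimes\IF_p$ is the reduction of a full exceptional collection (Corollary \ref{cor:Pm}).

Sections \ref{sn:bases} and \ref{sn:monod} contain background, on Stokes bases and on the monodromy map respectively. Section \ref{sn:dense} proves Theorem \ref{thm:dense}, in a stronger form that allows certain analytic subsets. That form is used in Section \ref{sn:trans} to prove Theorem \ref{thm:trans}, and Section \ref{sn:modp} proves Theorem \ref{thm:modp}. Stefanov's classification is needed only for the two corollaries just mentioned. We do not classify orbit closures on the whole dual Poisson Lie group, in which $U_+$ is itself a proper invariant subvariety.

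\section{Stokes Bases and Flags}\label{sn:bases}

In this section the ground field has characteristic different from $2$, and statements about varieties refer to its algebraic closure. Suppose $(K,\chi)$ has a Stokes basis $e$, so that
$$\chi(e_i,e_i)=1,\qquad \chi(e_j,e_i)=0\quad(i<j).$$
Put $q(v)=\chi(v,v)$ and $(v,w)=\chi(v,w)+\chi(w,v)$. We call $v$ a \emph{unit vector} if $q(v)=1$. For $i<j$ the entries of $S$ are $s_{ij}=\chi(e_i,e_j)=(e_i,e_j)$, and the rank of $q$ is that of $S+S^T$.

{\bf Flags.}\ \ The form $\chi$ is non-degenerate on each $F_i=\langle e_1,\dots,e_i\rangle$. Conversely, given any flag with this property, the vectors $v\in F_i$ with $\chi(v,F_{i-1})=0$ form a line on which $q$ does not vanish. So Stokes bases modulo signs are the points of a Zariski open subset $\Fl^\chi$ of the flag variety. It is irreducible of dimension $n(n-1)/2$, and the $s_{ij}^2$ are regular functions on it.

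{\bf The braid group action.}\ \ Let $W=\langle e_i,e_{i+1}\rangle$ and $s=s_{i,i+1}$. Define $\rho\in GL(W)$ by
$$\rho(e_i)=se_i-e_{i+1},\qquad\rho(e_{i+1})=e_i .$$
One checks that $\rho$ preserves $\chi|_W$. Its eigenvalues are $\zeta^{\pm1}$, where $\zeta+\zeta^{-1}=s$. The generator $\sigma_i$ of the braid group replaces $e_i,e_{i+1}$ by their images under $\rho$ and fixes the other vectors. This is the usual mutation, up to sign, and it gives an action on $\Fl^\chi$. Since $s$ is unchanged, $\sigma_i^j$ acts through $\rho^j$. Thus $\sigma_i$ moves only $F_i$, and acts on the line $\IP(F_{i+1}/F_{i-1})$ by a M\"obius transformation.

We will often use two simple facts. Indecomposability is constant on orbits. Also $\sigma_i^{-1}$ moves $e_{i+1}$ one place to the left without changing it. Hence any subsequence of a Stokes basis can be brought to the front unchanged, and for $m>k$ the vector $e_m$ can be brought to position $k+1$ by a braid in $\sigma_{k+1},\dots,\sigma_{n-1}$.

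\begin{lem}\label{lem:nonconst}
Suppose that $q$ has rank at least $2$ on $F_k$ and that $e_{k+1}$ is not orthogonal to $F_k$. Then $s_{k,k+1}^2$ is non-constant on the variety of flags obtained by varying $F_1,\dots,F_{k-1}$.
\end{lem}
\begin{proof}
On this variety $e_{k+1}$ is fixed up to sign, and the line of $e_k$ runs over a dense open subset of $\IP(F_k)$. The function is $(v,e_{k+1})^2/q(v)$, evaluated at $v=e_k$. Its numerator is a quadratic form of rank one, and its denominator has rank at least two.
\end{proof}

\begin{lem}\label{lem:plane}
Let $W,s,\rho,\zeta$ be as above, with $s\ne\pm2$. Let $v\notin W$ be a unit vector, with projection $w$ to $W$ for the form $(\,,\,)$. The unit vectors of $W$ have a parameterisation $u(\tau)$, $\tau\neq0$, such that $\rho u(\tau)=u(\zeta\tau)$ and
$$(u(\tau),v)=a\tau+b\tau^{-1},\qquad 2ab=(w,w).$$
Here $(a,b)\ne(0,0)$ if and only if $w\neq0$, and $ab\ne1$ if and only if $q$ has rank $3$ on $W+\langle v\rangle$.
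\end{lem}
\begin{proof}
Eigenvectors $\epsilon,\epsilon'$ of $\rho$ are isotropic. Normalise them by $(\epsilon,\epsilon')=1$ and put $u(\tau)=\tau\epsilon+\tau^{-1}\epsilon'$. Then $w=b\epsilon+a\epsilon'$ and $(v-w,v-w)=2-2ab$.
\end{proof}

In particular an indecomposable complex Stokes matrix with $n\ge3$ and an entry of modulus greater than $2$ has an infinite orbit.

{\bf Finite orbits.}\ \ Define $\kappa\in GL(K)$ by $\chi(w,\kappa v)=\chi(v,w)$, so that $\kappa$ has matrix $S^{-1}S^T$. Stefanov's theorem \cite{St} says that if $n\ge3$ and an indecomposable complex $S$ has a finite orbit, then $S+S^T$ is the Gram matrix of $n$ roots, not necessarily independent, of a finite Coxeter group. Now $-\kappa$ is a product of the reflections in the $e_i$, and is the identity on the radical of $(\,,\,)$. So for such an $S$ we have
\begin{equation}\label{eq:finite}
(\kappa^N-1)^2=0\quad\text{for some }N\ge1 .
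\end{equation}

\section{The Monodromy Map}\label{sn:monod}

Here we recall Dubrovin's description \cite{Du1,Du2} of semisimple Frobenius manifolds, in a form adapted to flags.

{\bf Calibrations.}\ \ Let $H$ be the space of flat vector fields of a Frobenius manifold $M$, let $\eta$ be the metric, and write $*$ for the adjoint with respect to $\eta$. The grading operator $\mu=-\mu^*$ is assumed diagonalisable, as usual. Let $\cU$ denote multiplication by the Euler field. There is a constant matrix $R=R_1+R_2+\cdots$ with
$$[\mu,R_k]=kR_k,\qquad R_k^*=(-1)^{k+1}R_k,$$
and, locally on $M$, a series $\Phi=1+\Phi_1z+\cdots$ satisfying $\partial_\alpha\Phi=z(\partial_\alpha\,\cdot\,)\Phi$ and
\begin{gather}
\Phi(-z)^*\,\Phi(z)=1,\label{eq:unit}\\
k\Phi_k+[\Phi_k,\mu]=\cU\Phi_{k-1}-\textstyle\sum_{j\ge1}\Phi_{k-j}R_j\qquad(k\ge1).\label{eq:hom}
\end{gather}
Such a series is a \emph{calibration}. Its coefficient $\Phi_1$ is the Hessian of a potential, with one index raised. Equation \eqref{eq:hom} says that $Y=\Phi z^\mu z^R$ solves
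\begin{equation}\label{eq:ode}
z\,dY/dz=(z\,\cU+\mu)Y ,
\end{equation}
so $\Phi$ is entire in $z$.

Now fix $H,\eta,\mu,R$ and forget $M$.

\begin{defn}
$\cY$ is the set of series $\Phi\in1+z\End(H)[[z]]$ satisfying \eqref{eq:unit} and \eqref{eq:hom}, where $\cU:=\Phi_1+[\Phi_1,\mu]+R_1$, and for which $\cU$ has distinct eigenvalues.
\end{defn}

If $k$ is not a difference of eigenvalues of $\mu$, then \eqref{eq:hom} expresses $\Phi_k$ polynomially in terms of the earlier coefficients. So $\cY$ is an algebraic variety. The operator $\cU$ is self-adjoint. Let $u_i$ be its eigenvalues and $\pi_i$ its spectral projectors. The $u_i$ give a morphism from $\cY$ to the space $\IB$ of $n$-element subsets of $\IC$.

{\bf Stokes data.}\ \ The form
$$\chi(v,w):=\eta\bigl(Y(e^{\pi i}z)v,\,Y(z)w\bigr)=\eta\bigl(e^{\pi i\mu}e^{\pi iR}v,\,w\bigr)$$
on $H$ does not depend on $\Phi$, and has $\kappa=e^{2\pi i\mu}e^{2\pi iR}$. Suppose that the $u_i$ have increasing real parts, and let $\psi_i$ be corresponding orthonormal eigenvectors of $\cU$. Equation \eqref{eq:ode} has unique solutions $y_i=(\psi_i+O(1/z))e^{zu_i}$ as $z\to\infty$ in a sector slightly larger than $0\le\arg z\le\pi$. Write $y_i=Ye_i$. Letting $z\to+\infty$ in the definition of $\chi$ shows that $e$ is a Stokes basis of $(H,\chi)$. Its Gram matrix is the Stokes matrix of \eqref{eq:ode}, up to conventions which do not affect our hypotheses.

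Continuing in $u$ we obtain the \emph{monodromy map} $\nu:\wt\cY\to\wt\IB\times\Fl^\chi$. Here $\wt\IB$ is the universal cover of $\IB$ and $\wt\cY=\cY\times_\IB\wt\IB$.

\begin{prop}[See \cite{Du2,Ma}]\label{prop:RH}
The map $\nu$ is braid equivariant, and is biholomorphic onto the complement of a closed analytic subset $\Theta$. The sets $(\wt\IB\times\{F\})\setminus\Theta$ correspond to the leaves of the algebraic foliation of $\cY$ defined by
\begin{equation}\label{eq:fol}
d\Phi=z\Bigl(\sum\pi_i\,du_i\Bigr)\Phi .
\end{equation}
\end{prop}
\begin{proof}
We recall the inverse construction. Given $(u,e)$, glue the connection on the $z$-plane with fundamental solution $z^\mu z^R$ to the germ at infinity having exponential factors $e^{zu_i}$ and the Stokes data defined by $e$. This gives a holomorphic family of bundles of degree zero on $\IP^1$. They are trivial outside a closed analytic subset $\Theta$ \cite{Ma}. A trivial one has a unique global frame agreeing with the given frame at $z=0$, and this frame defines $\Phi$. In it the connection has the form \eqref{eq:ode}, and \eqref{eq:unit} holds by Liouville's theorem. The isomonodromy equations \eqref{eq:fol} and the braid equivariance are in \cite[Lecture 4]{Du2}.
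\end{proof}

On a semisimple Frobenius manifold the $u_i$ are canonical coordinates, and $\pi_i$ is multiplication by $\partial/\partial u_i$. So near a point where the $u_i$ are distinct, a calibration identifies $M$ with an open piece of one leaf of \eqref{eq:fol}.

\section{Infinite Orbits are Dense}\label{sn:dense}

We now work over $\IC$. The monodromy map is transcendental, and an infinite orbit may be a discrete set, as the Markoff triples are. So we need a class of sets lying between the algebraic and the analytic ones. Say that an irreducible analytic set is \emph{of algebraic type} if some non-empty open subset of its smooth locus is biholomorphic to a smooth connected quasi-projective variety.

\begin{lem}\label{lem:values}
A non-constant holomorphic function $f$ on a set of algebraic type takes a value in the real interval $(0,4)$ at some smooth point where $df\neq0$.
\end{lem}
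\begin{proof}
Restrict $f$ to the normalisation of an algebraic curve on which it is non-constant. This is a compact Riemann surface with finitely many punctures, so its bounded holomorphic functions are constant. The complement of $[1,2]$ in $\IP^1$ is conformally a disc, so $f$ takes a value in $[1,2]$. Being an open map, it takes uncountably many values in $(0,4)$, and only countably many of these are critical.
\end{proof}

\begin{prop}\label{prop:key}
Let $\Omega\subset\Fl^\chi$ be a braid invariant subset, open in the classical topology. Let $Z\subset\Omega$ be a closed irreducible analytic subset of algebraic type, with finitely many braid translates. Suppose that $Z$ contains a flag whose Stokes matrix is indecomposable and has an infinite orbit. Then $\dim Z=n(n-1)/2$.
\end{prop}
\begin{proof}
The translates of $Z$ satisfy the same hypotheses, so we may replace $Z$ by a translate whenever we wish. Let $\mathfrak l_i$ be the line field on the flag variety along which only $F_i$ moves.

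\emph{Step 1: if $s_{i,i+1}^2$ is non-constant on $Z$, then $\mathfrak l_i$ is tangent to $Z^{\sm}$.}
Choose $m\ge1$ with $\sigma_i^mZ=Z$. By Lemma \ref{lem:values} there is a germ of real hypersurface in $Z^{\sm}$ on which $s_{i,i+1}^2\in(0,4)$. It contains a dense set of points $F$ at which $|\zeta|=1$ and $\zeta$ is not a root of unity. At such a point $\sigma_i^m$ acts on $\IP(F_{i+1}/F_{i-1})$ as an irrational rotation. Its fixed points are isotropic, so $F$ is not one of them, and the orbit of $F$ is dense in a circle through $F$. Since $Z$ is closed in the open set $\Omega$, it contains an arc of this circle around $F$. Hence $\mathfrak l_i\subset T_FZ$.

The locus where $\mathfrak l_i$ is tangent is therefore a complex analytic subset of the connected manifold $Z^{\sm}$ containing a real hypersurface. So it is all of $Z^{\sm}$.

\emph{Step 2: the first direction.}
If every $s_{ij}^2$ were constant on $Z$, then $S$ would take finitely many values on $Z$, and so also on the finitely many translates. This contradicts the existence of an infinite orbit. Bringing a suitable pair to the front, we may suppose that $s_{12}^2$ is non-constant on $Z$. By Step 1, $\mathfrak l_1$ is tangent to $Z^{\sm}$.

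\emph{Step 3: propagation.}
Suppose that $s_{12}^2$ is non-constant and that $\mathfrak l_1,\dots,\mathfrak l_{k-1}$ are tangent to $Z^{\sm}$, where $2\le k<n$. As $Z$ contains an indecomposable flag, there is an $m>k$ such that $e_m$ is not orthogonal to $F_k$ at the generic point of $Z$. Bring $e_m$ to position $k+1$. The braid used commutes with varying $F_1,\dots,F_{k-1}$, so our hypotheses persist.

The fields $\mathfrak l_i$ correspond to the simple root spaces. Thus $\mathfrak l_1,\dots,\mathfrak l_{k-1}$ generate, under brackets, all directions in which only $F_1,\dots,F_{k-1}$ move. It follows that near a smooth point, $Z$ contains every flag obtained by a small variation of these subspaces. At a generic point $s_{12}^2\ne4$, so $q$ has rank at least $2$ on $F_k$. Lemma \ref{lem:nonconst} now shows that $s_{k,k+1}^2$ is non-constant on $Z$. By Step 1, $\mathfrak l_k$ is tangent to $Z^{\sm}$.

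By induction some translate of $Z$ is tangent to all of $\mathfrak l_1,\dots,\mathfrak l_{n-1}$, and these generate the tangent bundle of the flag variety.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Suppose that the orbit of $S$ is infinite. The Zariski closure in $\Fl^\chi$ of the orbit of $e$ has finitely many components, which are permuted by the braid group. Apply Proposition \ref{prop:key}, with $\Omega=\Fl^\chi$, to a component containing the flag of $e$. This gives the first assertion. The second follows, because the matrices of $U_+$ congruent to $S$ are the Gram matrices of the Stokes bases of $(K,\chi)$.
\end{proof}

\section{Transcendence of Frobenius Manifolds}\label{sn:trans}

The plan is to take the Zariski closure on the side of the differential equations, and then to transport it by the monodromy map.

\begin{proof}[Proof of Theorem \ref{thm:trans}]
Let $\cZ\subset\cY$ be the Zariski closure of the piece of leaf defined by $M$. It is irreducible, and its dimension is the transcendence degree in question. By Proposition \ref{prop:RH}, $\cY$ is irreducible of dimension
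$$n+n(n-1)/2=n(n+1)/2 .$$
So we must show that $\cZ=\cY$.

Since the foliation \eqref{eq:fol} is algebraic, $\cZ$ is a union of leaves. Let $\wt\cZ$ be its preimage in $\wt\cY$. Let $\Omega\subset\Fl^\chi$ be the projection of the complement of $\Theta$, which is open and braid invariant. For $F\in\Omega$ the set $(\wt\IB\times\{F\})\setminus\Theta$ is connected, being the complement of a proper analytic subset. Therefore
$$\nu(\wt\cZ)=(\wt\IB\times Z)\setminus\Theta$$
for a braid invariant subset $Z\subset\Omega$. Intersecting with slices $u=\text{const}$ shows that $Z$ is a closed analytic subset of $\Omega$. It contains the flag of $M$. We verify the other two hypotheses of Proposition \ref{prop:key}.

\emph{Finiteness.} The connected components $Z'$ of $Z^{\sm}$ correspond bijectively to the connected components $(\wt\IB\times Z')\setminus\Theta$ of $\wt\cZ^{\sm}$. Now $\wt\cZ^{\sm}$ is the covering of the connected variety $\cZ^{\sm}$ pulled back from $\wt\IB\to\IB$. The morphism $\cZ^{\sm}\to\IB$ is dominant, so the image of $\pi_1(\cZ^{\sm})$ has finite index in $\pi_1(\IB)$. Hence $Z$ has finitely many irreducible components.

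\emph{Algebraic type.} Given $Z'$, choose $u\in\wt\IB$ such that $\{u\}\times Z'$ is not contained in $\Theta$. The monodromy map identifies $(\{u\}\times Z')\setminus\Theta$ with a connected component of a fibre of $\cZ^{\sm}\to\IB$. This fibre is a smooth quasi-projective variety.

Proposition \ref{prop:key} therefore applies to a component of $Z$ containing the flag of $M$. It gives $\dim\cZ=n+n(n-1)/2$, as required.

Under the further hypothesis on $\mu$, equation \eqref{eq:hom} shows that every $\Phi_k$ is a polynomial in the entries of $\Phi_1$. So the field is generated by the $n(n+1)/2$ second derivatives of the potential, and they must be algebraically independent.
\end{proof}

\begin{cor}\label{cor:fano}
Let $X$ be a Fano manifold of dimension at least $2$, with even cohomology of dimension $n$. Suppose that its genus zero Gromov--Witten potential converges near a point where the big quantum product is semisimple. Then the genus zero two-point descendant correlators generate a field of transcendence degree $n(n+1)/2$.
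\end{cor}
\begin{proof}
Here $R$ is cup product with $c_1(X)$ \cite{Du2}, and $\kappa=\pm e^{2\pi iR}$. We check the two hypotheses of Theorem \ref{thm:trans}.

Suppose that $S$ were decomposable. Then there is an isometry $J$ of $\chi$ with $Je_i=\pm e_i$, where both signs occur. It commutes with $\kappa$, and so with $R$. Thus it preserves the weight filtration of $R$, which by the hard Lefschetz theorem is the filtration by degree. It follows that
$$G(z):=YJY^{-1}=\Phi\,z^\mu Jz^{-\mu}\,\Phi^{-1}$$
is entire and that $G(0)$ commutes with $\mu$. Since $Gy_i=\pm y_i$, in the upper half plane $G$ tends to the operator $\psi_i\mapsto\pm\psi_i$. It is also bounded in the lower half plane, as $G(-z)^*G(z)=1$. So $G$ is constant and equal to that operator. The unit $1\in H^0(X)$ spans an eigenspace of $\mu$, so is an eigenvector of $G$. But it is the sum of the idempotents, and thus has a non-zero component along every $\psi_i$. Hence all the signs agree, a contradiction.

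Finally $c_1(X)^2\ne0$, so $\kappa$ has a Jordan block of size at least $3$. By \eqref{eq:finite} the orbit of $S$ is infinite.
\end{proof}

\begin{rmk}
For $X=\IP^m$ the classification of finite orbits is not needed. The Stokes matrix is braid equivalent to the Gram matrix of $\mathcal O,\dots,\mathcal O(m)$ \cite{Gu}, which is indecomposable and has an entry $m+1>2$. The transcendence degree is $(m+1)(m+2)/2$.
\end{rmk}

\section{Stokes Matrices Modulo $p$}\label{sn:modp}

Now let the ground field be $\IF_p$, with $p$ large in terms of $n$. Throughout, ``bounded'' means bounded independently of $p$ and $\chi$. Let $\Sigma_N$ be the set of numbers $\zeta+\zeta^{-1}$ with $\zeta^{2b}=1$ for some $1\le b\le N$. It contains $0$ and $\pm2$, and $\Sigma_5$ has $11$ elements.

\begin{defn}
A Stokes basis is \emph{ordinary} if it is indecomposable, $S+S^T$ has rank at least $3$, and some matrix in its orbit has an entry outside $\Sigma_{30}$. A number is \emph{primitive} if it equals $\pm(\zeta+\zeta^{-1})$ for a generator $\zeta$ of $\IF_p^*$.
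\end{defn}

We will show that the ordinary bases of $(K,\chi)$ form a single orbit. Primitive entries play the role that irrational rotations played in Section \ref{sn:dense}. Indeed if $s_{i,i+1}$ is primitive then, by Lemma \ref{lem:plane}, the group generated by $\rho$ and $-1$ is transitive on the unit vectors of $W$ defined over $\IF_p$.

{\bf The input.}\ \ We use the following theorem of Chen \cite{Ch2}.

\smallskip
\emph{Let $p$ be sufficiently large and $t\in\IF_p\setminus\{2\}$. Consider the triples $(x,y,z)=(\operatorname{tr}A,\operatorname{tr}B,\operatorname{tr}AB)$, where $A,B$ generate $SL_2(\IF_p)$ and $x^2+y^2+z^2-xyz=t+2$. They form a single orbit under the group generated by the Vieta involutions, the permutations and the double sign changes.}
\smallskip

\begin{lem}\label{lem:input}
Let $n=3$ and let $q$ have rank $3$. If $S$ is indecomposable and has an entry outside $\Sigma_5$, then some matrix in its orbit has a primitive entry.
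\end{lem}
\begin{proof}
Let $x,y,z$ be the entries of $S$. Then $\det(S+S^T)=2(2-t)$, so $t\ne2$. The triple comes from a pair in $SL_2(\IF_p)$ \cite{Mac}, which is irreducible as $t\neq2$. By Dickson's classification, such a pair generates unless two of $x,y,z$ vanish or all three lie in $\Sigma_5$. So ours generates. The same surface contains a generating triple with $x$ primitive: for such an $x$ the conic in $(y,z)$ has at least $p-1$ points, and we take one with $yz\ne0$. Up to permutations and signs each Vieta involution is a braid move, so Chen's theorem gives the result.
\end{proof}

{\bf Flags in rank three.}\ \ We need transitivity on Stokes bases, and not just on their Gram matrices. For this we adapt the sieve of Bourgain, Gamburd and Sarnak \cite{BGS}.

\begin{lem}\label{lem:sieve}
Let $C$ be a smooth projective absolutely irreducible curve over $\IF_p$ of bounded genus. Let $f_1,\dots,f_m$, $m\le2$, be functions on $C$ of bounded degree, each having a pole of order $1$ or $2$. Suppose that each of the $2m$ functions $f_j\pm2$ has a simple zero at which the others have neither a zero nor a pole. Then all the $f_j$ are primitive at $p^{1-o(1)}$ points of $C(\IF_p)$.
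\end{lem}
\begin{proof}
Let $C'$ be obtained by adjoining $\zeta_j$ with $\zeta_j+\zeta_j^{-1}=f_j$. The $f_j^2-4$ are independent modulo squares over $\overline\IF_p$. So $C'$ is absolutely irreducible, and has involutions inverting each $\zeta_j$ separately. We claim that if $\ell$ is prime and $\prod\zeta_j^{a_j}$ is an $\ell$th power in $\overline\IF_p(C')$, then $\ell$ divides every $a_j$.

If $\ell$ is odd, the $j$th involution shows that $\zeta_j^{2a_j}$ is an $\ell$th power. As $\zeta_j$ has a zero whose order is a power of $2$, we get $\ell\mid a_j$. If $\ell=2$, note that $\zeta_j(f_j+2)=(\zeta_j+1)^2$. So $\prod(f_j+2)^{a_j}$ is, modulo squares in $\overline\IF_p(C)$, a product of some of the $f_j^2-4$. The zeros of the $f_j-2$ show that this product is empty. The zeros of the $f_j+2$ then show that the $a_j$ are even.

The indicator function of the generators of $\IF_p^*$ is
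$$\frac{\varphi(p-1)}{p-1}\sum_{d\mid p-1}\frac{\mathrm{m}(d)}{\varphi(d)}\sum_{\operatorname{ord}\psi=d}\psi ,$$
where $\mathrm m$ is the M\"obius function and $\psi$ runs over multiplicative characters. Apply it to each $\zeta_j$ and sum over $C'(\IF_p)$. The trivial characters contribute $p^{1-o(1)}$. By the claim and Weil's bound, every other character sum is $O(p^{1/2})$. Since $p-1$ has $p^{o(1)}$ divisors, these contribute $p^{1/2+o(1)}$ in total.
\end{proof}

\begin{prop}\label{prop:three}
If $n=3$, the ordinary bases of $(K,\chi)$ form a single orbit.
\end{prop}
\begin{proof}
View a flag as a point $x$ on a line $L$ in $\IP(K)$, and consider only flags of indecomposable Stokes bases over $\IF_p$. Call $L$ primitive if $s_{12}$ is, and $x$ primitive if $s_{23}$ is. All flags having a given primitive line are in one orbit, and likewise for a primitive point. By Lemma \ref{lem:input} it suffices to connect two distinct primitive lines $L,L'$.

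On the conic of unit vectors $e_1$ in $L$, the function $s_{23}$ has the form $a\tau+b\tau^{-1}$, with $(a,b)\neq(0,0)$ and $ab\ne1$ (Lemma \ref{lem:plane}). So it has a simple pole, and $s_{23}\pm2$ have simple zeros. By Lemma \ref{lem:sieve} there are $p^{1-o(1)}$ primitive points $x$ on $L$. Choose one not on $L'$, represented by a unit vector.

Let $C_1$ be the conic of unit vectors $x'$ in $L'$, with the function $f_1=s_{23}$ of the flag $(x',L')$. Let $C_2$ be the conic of unit vectors $v$ with $\chi(v,x)=0$, with the function $f_2=\chi(x,v)$. As before, each $f_j$ has a simple pole and $f_j\pm2$ have simple zeros. Both conics are double covers of the pencil of lines through $x$, and the poles of $f_j$ lie at ramification points. The cover $C_2$ is branched at the lines on which $\chi$ is degenerate, and $f_2=\pm2$ at the lines on which $q$ is degenerate. Each of these two conditions defines a smooth conic in the dual plane, and $L$ satisfies neither.

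Let $B\subset L'$ consist of the branch points of $C_1$ and the images of the zeros of $f_1^2-4$. Only boundedly many lines through points of $B$ satisfy one of the two conditions. So, by avoiding boundedly many $x\in L$, we may assume that no line joining $x$ to $B$ does. The fibre product $C$ of $C_1$ and $C_2$ over the pencil then satisfies the hypotheses of Lemma \ref{lem:sieve}. We obtain a primitive point $x'\in L'$ such that the line $L''=xx'$ is primitive. The flags
$$(x,L),\quad(x,L''),\quad(x',L''),\quad(x',L')$$
therefore lie in one orbit.
\end{proof}

{\bf Higher rank.}\ \ The rest of the proof is an induction on $n$.

\begin{lem}\label{lem:sub}
If $n\ge4$, every ordinary basis is equivalent to one whose first $n-1$ vectors are ordinary.
\end{lem}
\begin{proof}
We may suppose $s_{12}\notin\Sigma_{30}$. We first look for three vectors satisfying the hypotheses of Lemma \ref{lem:input}. For $m\ge3$ write $e_m=w_m+v_m$, with $w_m\in W=F_2$ and $v_m$ orthogonal to $W$ for $(\,,\,)$. If $w_m\ne0$ and $(v_m,v_m)\ne0$ for some $m$, then $e_1,e_2,e_m$ will do. Otherwise each $m\geq3$ is of type I, meaning $w_m=0$, or of type II, meaning $(v_m,v_m)=0$ and hence $(w_m,w_m)=2$.

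There are $m$ of type II and $m'\ge3$ with $c:=(v_m,v_{m'})\ne0$. For if not, indecomposability would exclude type I, and then $q$ would have rank $2$. Powers of $\sigma_1$ replace $e_1$ by $u(\tau)$ for more than $30$ values of $\tau$. Put $y=(u(\tau),e_m)$ and $y'=(u(\tau),e_{m'})$. Half the Gram determinant of $u(\tau),e_m,e_{m'}$ for $(\,,\,)$ is
$$4-y^2-c^2\qquad\text{or}\qquad c\,\bigl(yy'-2(w_m,w_{m'})-c\bigr),$$
according as $m'$ has type I or II. By Lemma \ref{lem:plane} this is a non-constant Laurent polynomial in $\tau$, with at most $4$ zeros. At most $22$ values of $\tau$ give $y\in\Sigma_5$, and in type II at most $2$ give $y'=0$. Any other value gives the desired triple.

Bring the triple to the front. By Lemma \ref{lem:input} it is ordinary. Then, for $k=3,\dots,n-2$, bring to position $k+1$ a later vector that is not orthogonal to $F_k$.
\end{proof}

\begin{prop}\label{prop:all}
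For each $n\ge3$ and all large $p$, the ordinary bases of $(K,\chi)$ form a single orbit.
\end{prop}
\begin{proof}
Let $n\ge4$ and assume the result for $n-1$. Call a Stokes basis over $\overline\IF_p$ \emph{robust} if no $s_{i,i+1}$ lies in $\Sigma_{30}$, and $q$ has rank at least $3$ on the span of the first $n-1$ vectors and on the span of the last $n-1$. This is a Zariski open condition of bounded degree. Put
$$y^\perp=\{v:\chi(y,v)=0\},\qquad{}^\perp x=\{v:\chi(v,x)=0\}.$$

By Lemma \ref{lem:sub} it suffices to connect two ordinary bases whose first $n-1$ vectors are ordinary. Let $y,y'$ be their last vectors. By induction we may assume $y'\neq\pm y$. It is enough to find four robust bases over $\IF_p$ whose first and last vectors are
\begin{equation}\label{eq:chain}
(x,y),\quad(x,y''),\quad(x',y''),\quad(x',y').
\end{equation}
For then the inductive hypothesis, applied in turn in $y^\perp$, ${}^\perp x$, $y''^\perp$, ${}^\perp x'$ and $y'^\perp$, connects the two given bases.

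We claim that a generic basis with last vector $y$ is robust. Lemma \ref{lem:nonconst} shows that $s_{n-1,n}^2$ is non-constant on such bases. Applied to a suitable ordinary basis of $y^\perp$, with $k=2$, it shows that $s_{23}^2$ is non-constant on the flags of $y^\perp$. The same then holds for all $s_{ij}^2$ with $i<j<n$, since these functions are carried to $s_{12}^2$ by braids. The form $q$ has rank at least $3$ on $y^\perp$. The last $n-1$ vectors span ${}^\perp x$, where $x=e_1$, and this is a generic hyperplane through $y$. Since $q(y)\neq0$ and $n\ge4$, the rank of $q$ on it is at least $3$. This proves the claim, which also holds for $y'$.

Now choose generic unit vectors $x\in y^\perp$ and $x'\in y'^\perp$. The space ${}^\perp x'$ is a generic hyperplane through $y'$, and $y'\notin{}^\perp x$. So ${}^\perp x\cap{}^\perp x'$ is a generic hyperplane of ${}^\perp x$, and $q$ has rank at least $2$ on it. Choose a generic unit vector $y''$ in this intersection. Then $y''$ is generic among the unit vectors of ${}^\perp x$, and similarly of ${}^\perp x'$. There are robust bases beginning with $x$ and with $x'$, and the flags with given $F_1$ form an irreducible variety. Hence each pair in \eqref{eq:chain} extends to a robust basis.

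To complete each basis, choose $e_2,\dots,e_{n-2}$ successively and generically. Each is a unit vector in a subspace on which $q$ has rank at least $2$, by robustness. The vector $e_{n-1}$ is then determined up to sign. It is defined over the same field as the others, because $\det\chi$ is a square in $\IF_p$.

Thus every choice is that of a point on a quadric $q=1$ with $q$ of rank at least $2$, outside a proper subvariety of bounded degree. Such a quadric is absolutely irreducible. By the Lang--Weil estimate \cite{LW}, all the choices can be made over $\IF_p$ when $p$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:modp}]
Let $P\in\IZ[s]$ be the monic polynomial whose roots are the complex numbers in $\Sigma_{30}$. Require $P(s)=0$ for every entry $s$ of every matrix in the orbit of $S$. This defines a closed subscheme of $U_+$ which is finite over $\IZ$. Let $\cS_n$ be its set of points over the algebraic integers; their orbits are finite. The scheme is flat away from finitely many primes, so for large $p$ each of its $\IF_p$-points is a reduction of a member of $\cS_n$. The bases in the theorem are therefore ordinary, and Proposition \ref{prop:all} applies.
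\end{proof}

\begin{cor}\label{cor:Pm}
Let $m\ge2$ and let $p$ be large in terms of $m$. Then every Stokes basis of $K_0(\IP^m)\otimes\IF_p$, for the Euler form, is the reduction of the classes of a full exceptional collection in $D^b(\IP^m)$.
\end{cor}
\begin{proof}
Here $n=m+1$, and $\kappa$ is $(-1)^m$ times a single unipotent Jordan block. So every Stokes basis is indecomposable. The rank of $q$ is that of $\kappa+1$, which is at least $3$. The indecomposable members of the finite set $\cS_n$ satisfy \eqref{eq:finite} with a common $N$. If $p\nmid N$ this is impossible for a Jordan block of size $n\ge3$, so none of them reduces to a Gram matrix of our form. By Theorem \ref{thm:modp} all the Stokes bases lie in the orbit of $\mathcal O,\dots,\mathcal O(m)$. Finally, braids and sign changes are realised by mutations and shifts of exceptional collections.
\end{proof}

\renewcommand{\baselinestretch}{1}
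\end{document}
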